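\documentclass[12pt,a4paper,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{propo}{Proposition}[section]
\newtheorem{lemma}[propo]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\renewcommand\P{\mathbb{P}}
\newcommand\C{\mathbb{C}}
\newcommand\R{\mathbb{R}}
\newcommand\K{\mathbb{K}}
\newcommand\FF{\mathcal{F}}
\newcommand\lieg{\mathfrak{g}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\diag}{diag}
\newcommand\Stab{\mathrm{Stab}}
\newcommand\Bif{\mathrm{Bif}}
\newcommand\Rob{\mathrm{Rob}}
\newcommand\Den{\mathrm{Den}}
\newcommand\Rel{\mathrm{Rel}}

\title[Sullivan's dichotomy in higher rank]{Sullivan's dichotomy for higher rank representations}
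\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a holomorphic family of Zariski dense representations of a finitely generated group into a complex simple Lie group $G$, with at least $\dim G/B$ moduli. We prove that three properties are equivalent: the kernel is constant; the image is always discrete; near each point of a dense set of parameters, the family is proximally stable in some fundamental representation. For $\SL(3,\C)$, the support of the bifurcation current is therefore the closure of the non-discrete locus. We also treat split real groups: a generic free subgroup of $\SL(d,\R)$ is discrete if and only if its non-trivial elements have an eigenvalue gap at a common index.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

One of the basic entries of the dictionary between Kleinian groups and rational maps describes parameter spaces. Take a non-trivial holomorphic family of non-elementary representations of a finitely generated group into $\SL(2,\C)$. By a theorem of Sullivan \cite{Sul}, it is equivalent to ask that no new relation appears in the family, that all the images are discrete, or that no loxodromic element changes type. The parameter space thus splits into a stable part, and a part where non-discrete groups and accidental relations are dense. We refer to this as \emph{Sullivan's dichotomy}. Deroin and Dujardin \cite{DD} showed that the second part is the support of a bifurcation current, defined from the Lyapunov exponent of a random walk.

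Martin-Baillon \cite{MB} carried the theorem of Deroin and Dujardin to $\SL(d,\C)$. He calls a family \emph{proximally stable} if no proximal element ceases to be proximal, and proves that this happens exactly when the extremal Lyapunov exponents are pluriharmonic. He also shows that, inside such a family, faithfulness and discreteness pass from one parameter to all the others. This leaves open the dichotomy itself, which is what gives the bifurcation locus its meaning in rank one. Does stability force discreteness? Above all, do bifurcations destroy discreteness and create relations?

In rank one the last question is easy. An element which changes type becomes a rotation, and one can make its order finite or infinite at will. In higher rank this argument gives nothing. When two eigenvalues reach the same modulus the others are usually far apart, and the element still generates a discrete infinite group. A family can even bifurcate for one simple root while it stays Anosov, hence discrete, for another.

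The same difficulty appears in the problem of describing the representations which remain faithful, discrete or quasi-isometric after any small perturbation. Bochi--Potrie--Sambarino \cite{BPS}, Potrie \cite{Pot} and Kassel \cite{Kas} asked whether these are Anosov. Tsouvalas \cite{Tso1,Tso2} showed that they need not be, using hyperbolic groups which contain rigid subgroups. For free groups, Carvajales, Lessa and Potrie \cite{CLP} obtained positive answers for products of copies of $\SL(2,\R)$ and $\SL(2,\C)$, and for a class of reducible representations into $\SL(3,\R)$. Glutsyuk \cite{Glu} proved that non-discrete free subgroups are limits of non-free ones. We know of no earlier result which derives a spectral property from robust faithfulness for Zariski dense representations into a general simple group.

The present work proves the dichotomy in every complex simple Lie group. There is one bifurcation locus for each simple root, and the principle is the following.
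\begin{center}
\emph{In a family with enough moduli, dense representations and accidental relations accumulate exactly where all the simple roots bifurcate robustly.}
\end{center}
The condition on the moduli holds for the representation varieties of free groups and of surface groups. The method also applies to split real groups such as $\SL(d,\R)$. Precise statements are in Section~\ref{sec:results}.

\section{Preliminaries}

Let $\Gamma$ be a finitely generated group and let $\K$ be $\R$ or $\C$. When $\K=\C$, ``analytic'' means holomorphic. Let $G$ be the group of $\K$-points of a simply connected simple algebraic group which is split over $\K$, and $\lieg$ its Lie algebra. The main example is $\SL(d,\K)$.

\subsection{Proximal and elliptic elements}\label{sub:elements}

Fix a split maximal torus and a Borel subgroup $T\subset B$. We write $\Delta$ for the set of simple roots, $W$ for the Weyl group and $w_0$ for its longest element. Roots and weights are viewed as characters of $T$. We set
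\[
\FF=G/B,\qquad N=\dim_\K\FF .
\]
For $\beta\in\Delta$, let $V_\beta$ be the fundamental representation, with highest weight $\omega_\beta$ and highest weight vector $v_\beta$. Let $v_\beta^*$ be the linear form equal to $1$ on $v_\beta$ and to $0$ on the other weight spaces, and let $P_\beta=v_\beta\otimes v_\beta^*$. For $\SL(d,\K)$, the $V_\beta$ are the exterior powers of $\K^d$ and $N=d(d-1)/2$.

For $g\in G$ put $\ell_\beta(g)=\log|\mu_1/\mu_2|$, where $\mu_1,\mu_2,\dots$ are the eigenvalues of $g$ on $V_\beta$ by decreasing modulus. We say that $g$ is \emph{$\beta$-proximal} if $\ell_\beta(g)>0$, and \emph{loxodromic} if this holds for all $\beta$.

Fix $\alpha\in\Delta$. Let $E\subset V_\alpha$ be the sum of the two weight lines of weights $\omega_\alpha$ and $\omega_\alpha-\alpha$, and $\Pi$ the $T$-equivariant projector onto $E$. Any other weight is obtained from $\omega_\alpha-\alpha$ by subtracting simple roots, one of which is not $\alpha$. Let $G_\alpha$ be the open set of elements which are $\beta$-proximal for all $\beta\ne\alpha$. On $V_\alpha$, the first two eigenvalues of $g\in G_\alpha$ therefore strictly dominate the others, and
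\[
\tau_\alpha(g)=\frac{(\mu_1+\mu_2)^2}{\mu_1\mu_2}
\]
is an analytic function on $G_\alpha$. An element $g\in G_\alpha$ is $\alpha$-proximal if and only if $\tau_\alpha(g)\notin[0,4]$. For $A\in\PGL(2,\K)$ we define $\ell(A)$ and $\tau(A)$ by the same formulas.

\begin{definition}
An element $g$ is \emph{$\alpha$-elliptic} if $g\in G_\alpha$ and $\tau_\alpha(g)\in(0,4)$.
\end{definition}

The copy of $\SL(2,\K)$ attached to $\alpha$ acts on $E$ in the standard way and commutes with $\ker\alpha$. Let $r_\theta$, $\theta\in\K$, be its one-parameter group of rotations. An $\alpha$-elliptic element is conjugate into the Levi subgroup of $\alpha$, whose quotient by $\ker\alpha$ is $\PGL_2$. It can thus be written
\begin{equation}\label{eq:normal}
g=\kappa\, r_\zeta\, z\,\kappa^{-1},\qquad z\in\ker\alpha,\quad |\beta(z)|>1\ \text{ for }\beta\in\Delta\setminus\{\alpha\},
\end{equation}
with $\zeta$ real and $\tau_\alpha(g)=4\cos^2\zeta$. Since $g$ is regular semisimple, this decomposition extends analytically to nearby elements, with $\zeta\in\K$. In the same way, an analytic family of loxodromic elements can locally be conjugated analytically into $\{t\in T: |\beta(t)|>1\ \forall\beta\in\Delta\}$.

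We say that a sequence $(g_k)$ in $G$ \emph{tends to} $M\in\PGL(E)$ if
\[
[g_k]\to[M\Pi]\ \text{in }\P\End V_\alpha,\qquad [g_k]\to[P_\beta]\ \text{in }\P\End V_\beta\quad(\beta\neq\alpha).
\]
We call $h\in G$ \emph{admissible} if $\Pi h\Pi$ is invertible on $E$ and $P_\beta hP_\beta\ne0$ for $\beta\ne\alpha$. This is a Zariski open condition. Let $\pi(h)\in\PGL(E)$ be the class of $\Pi h\Pi|_E$. The rational map $\pi$ is dominant, as one sees on the above copy of $\SL(2,\K)$. If $g_k$ and $g_k'$ tend to $M$ and $M'$, and $h_k$ converges in $G$ to an admissible $h$, then $g_kh_kg_k'$ tends to $M\pi(h)M'$.

We will use the following form of ping-pong.

\begin{lemma}\label{lem:pingpong}
Let $P$ be a projector of rank one of a vector space $V$, and $\mathcal V$ a neighborhood of $[P]$ in $\P\End V$. There is a neighborhood $\mathcal U$ of $[P]$ such that all products of elements of $\mathcal U$ lie in $\mathcal V$, and such that any limit of such products, with lengths going to infinity, has rank one.
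\end{lemma}

\begin{proof}
If $\mathcal U$ is small, its elements map a fixed ball around the point $\operatorname{im}P\in\P V$ into an arbitrarily small concentric ball, with Lipschitz constant $1/2$. The same is true of the transposes. Both properties pass to products, and the Lipschitz constants multiply. Now if a sequence of endomorphisms shrinks a fixed open subset of $\P V$ to a point, its limits in $\P\End V$ have that point as image. The two assertions follow.
\end{proof}

\subsection{Zariski dense subgroups}

\emph{Zariski density always refers to $G$ as a real algebraic group}, also when $\K=\C$. The real Lie algebra $\lieg$ is simple, so a Zariski dense subgroup is either discrete or dense. Such a subgroup contains loxodromic elements \cite[Ch.~6]{BQ}. By Burnside's theorem it spans $\End V_\beta$ and $\End_\K\lieg$ over $\K$.

\begin{lemma}\label{lem:goursat}
Let $\rho,\rho':\Gamma\to G$ be Zariski dense, and let $S^+$ be a subsemigroup which generates $\Gamma$ as a group. If $(\rho,\rho')(S^+)$ is not Zariski dense in $G\times G$, then $\Ad\rho$ and $\Ad\rho'$ are conjugate by an automorphism of the real Lie algebra $\lieg$. In particular $\re\tr\Ad\rho=\re\tr\Ad\rho'$.
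\end{lemma}

\begin{proof}
The Zariski closure of $(\rho,\rho')(S^+)$ is a group, so it contains $(\rho,\rho')(\Gamma)$. Its Lie algebra is a proper subalgebra of $\lieg\oplus\lieg$ which projects onto both factors. It is therefore the graph of an automorphism, and this graph is invariant under $\Ad(\rho,\rho')(\Gamma)$.
\end{proof}

We also need two classical theorems.
\begin{itemize}
\item \emph{Kleiman} \cite{Kle}. Let $Y,Y'$ be smooth locally closed subvarieties of the complex flag variety. For $g$ in a non-empty Zariski open set, $gY$ and $Y'$ are transverse. In particular they are disjoint if $\dim Y+\dim Y'<N$.
\item \emph{Borel} \cite{Bor}. For any non-trivial element of the free group of rank $n$, the word map $G^n\to G$ is dominant.
\end{itemize}

\subsection{Families of representations}

Let $(\rho_\lambda)_{\lambda\in\Lambda}$ be an analytic family of representations $\Gamma\to G$, where $\Lambda$ is a connected $\K$-analytic manifold. Put $t_\gamma(\lambda)=\tr\Ad\rho_\lambda(\gamma)$. The \emph{number of moduli} of the family is the maximum over $\Lambda$ of the dimension of the span of the differentials $dt_\gamma$, $\gamma\in\Gamma$. It is attained on a dense open set.

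Let $\Gamma_0=\bigcap_\lambda\ker\rho_\lambda$. We say that $\rho_\lambda$ has an \emph{accidental relation} if $\ker\rho_\lambda\ne\Gamma_0$. We set
\[
\Rel=\{\lambda:\ker\rho_\lambda\ne\Gamma_0\},\qquad
\Den=\{\lambda:\rho_\lambda(\Gamma)\text{ is dense in }G\}.
\]
The next definition is that of \cite{MB}, applied to the action on $V_\alpha$.

\begin{definition}
The family is \emph{$\alpha$-stable} on an open set $U$ if, for each $\gamma\in\Gamma$, the element $\rho_\lambda(\gamma)$ is $\alpha$-proximal either for all $\lambda\in U$ or for none. The union of these open sets is $\Stab_\alpha$, and its complement is $\Bif_\alpha$.
\end{definition}

Finally, $\gamma$ is an \emph{active $\alpha$-elliptic element at $\lambda_0$} if $\rho_{\lambda_0}(\gamma)$ is $\alpha$-elliptic and $\lambda\mapsto\tau_\alpha(\rho_\lambda(\gamma))$ is not constant near $\lambda_0$. None of these notions changes if we conjugate the family by an analytic map $\Lambda\to G$.

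\section{Results}\label{sec:results}

Our standing assumption on families is:
\begin{center}
\emph{$\rho_\lambda(\Gamma)$ is Zariski dense for every $\lambda\in\Lambda$.}
\end{center}
Here is the main theorem.

\begin{theorem}\label{th:main}
Suppose that $\K=\C$ and that the family has at least $N$ moduli. For a non-empty open set $U\subset\Lambda$, the following are equivalent:
\begin{enumerate}
\item the representations $\rho_\lambda$, $\lambda\in U$, all have the same kernel;
\item $\rho_\lambda(\Gamma)$ is discrete for every $\lambda\in U$;
\item $\bigcup_{\alpha\in\Delta}\Stab_\alpha$ is dense in $U$.
\end{enumerate}
In other words, $\Rel$, $\Den$ and the interior of $\bigcap_\alpha\Bif_\alpha$ have the same closure.
\end{theorem}

Part of this holds for every non-trivial family.

\begin{theorem}\label{th:robust}
Suppose that $\K=\C$ and that the family has at least one modulus. For every $\alpha\in\Delta$, the set $\Bif_\alpha$ is the closure of its interior, and for $\lambda\in\Stab_\alpha$ the representation $\rho_\lambda$ has discrete image and kernel $\Gamma_0$.
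\end{theorem}

In $\SL(3,\C)$ inversion exchanges the two simple roots, so there is only one bifurcation locus. Combining the two theorems with the main theorem of \cite{MB}, we get an exact counterpart of the rank one picture. The Lyapunov exponents below are those of any random walk on $\Gamma$ which has an exponential moment and whose support generates $\Gamma$ as a semigroup.

\begin{corollary}\label{cor:sl3}
For a family of representations into $\SL(3,\C)$ with at least three moduli, the following are equivalent: the kernel is constant; all the images are discrete; the family is proximally stable; the Lyapunov exponents are pluriharmonic. The bifurcation locus is the closure of $\Den$, and also the closure of $\Rel$.
\end{corollary}

We next apply Theorem~\ref{th:main} to whole representation varieties. The following statement covers non-abelian free groups and closed orientable surface groups of genus at least two.

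\begin{corollary}\label{cor:def}
Suppose that $\K=\C$ and that $\Gamma$ has a presentation with at least two more generators than relations. The set of Zariski dense representations $\Gamma\to G$ has a dense open subset in which each $\rho$ satisfies exactly one of the following:
\begin{enumerate}
\item $\rho(\Gamma)$ is dense, and $\rho$ is a limit of non-faithful representations;
\item near $\rho$, the representations are discrete, have the same kernel, and form an $\alpha$-stable family for some $\alpha$.
\end{enumerate}
If $\Gamma$ is free, every non-empty open subset of $\Hom(\Gamma,G)$ consisting of faithful representations, or of discrete ones, contains a non-empty open set on which all the $\rho(\gamma)$, $\gamma\neq1$, are $\alpha$-proximal for one fixed $\alpha$.
\end{corollary}

Over $\R$, being elliptic is an open condition, and the result takes the following form.

\begin{theorem}\label{th:real}
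Suppose that $\K=\R$ and that the family has at least $N$ moduli. If for every $\alpha\in\Delta$ there is an active $\alpha$-elliptic element at $\lambda_0$, then $\lambda_0$ lies in the closure of $\Rel$ and in the closure of $\Den$.
\end{theorem}

\begin{corollary}\label{cor:real}
Let $\Gamma$ be a non-abelian free group.
\begin{enumerate}
\item For $\rho$ in a residual subset of $\Hom(\Gamma,\SL(d,\R))$, the group $\rho(\Gamma)$ is discrete if and only if there is an index $j$ such that, for all $\gamma\ne1$, the $j$-th and $(j+1)$-th eigenvalues of $\rho(\gamma)$ have different moduli.
\item If the image of $\rho:\Gamma\to\SL(3,\R)$ contains a matrix with a non-real eigenvalue, then $\rho$ is a limit of dense representations and a limit of non-faithful ones.
\end{enumerate}
\end{corollary}

In particular, a robustly quasi-isometric representation of a non-abelian free group into $\SL(3,\R)$, in the sense of \cite{CLP}, has only real eigenvalues.

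\subsection{Hypotheses of the theorems}

The proof of Theorem~\ref{th:main} spends one parameter for each letter of a reduced expression of $w_0$. This is the origin of the bound $N$, which equals $1$ for $\SL(2,\C)$. We do not know the smallest number of moduli for which the theorem holds. For general $G$ we do not claim that the sets $\Stab_\alpha$ cover $U$ in (3), because the proof does not prevent the loci $\Bif_\alpha$ from meeting along their boundaries only.

\subsection{Outline of the proof}

In Section~\ref{sec:easy} we check that $\Rel$ lies in the closure of $\Den$. The rest of the proof has two parts.

In Section~\ref{sec:robust} we show that a bifurcation for $\alpha$ produces an $\alpha$-elliptic element. Words in its powers imitate arbitrary elements of $\PGL(2,\C)$. This gives an open set of parameters in which \emph{every} non-trivial subfamily bifurcates for $\alpha$. The mechanism is of the same kind as the blenders of Bonatti and D\'iaz \cite{BD}, which were used in holomorphic dynamics to create robust bifurcations \cite{Duj} and many independent ones \cite{GTV}. Where all the roots bifurcate, we can then create $N$ independent elliptic elements, for any prescribed sequence of roots.

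In Section~\ref{sec:sweep} we use them one after the other to move a flag. With arbitrarily small changes of the parameter, the flag sweeps out a Schubert curve, then a Schubert surface, and finally all of $\FF$. We can then make two loxodromic elements share their attracting flag, and this forces a relation. The first step has a precedent in the work of Dey and Hurtado \cite{DH}, who use non-real eigenvalues to show that certain subgroups of $\SL(3,\R)$ have full limit set.

\subsection{Comparison of the different notions of stability}

Sullivan's paper \cite{Sul} contains the dichotomy, and also the deeper fact that a non-rigid torsion-free Kleinian group which is stable in its representation variety is convex cocompact. We generalize the former only. We do not decide whether an $\alpha$-stable open set of representations of a free group into a complex group must consist of Anosov representations, a question raised in \cite{MB}. By Corollary~\ref{cor:def}, a positive answer would imply that Anosov representations are dense among the robustly faithful ones.

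Two other analogies are worth recording. The first assertion of Theorem~\ref{th:robust} is the counterpart for representations of a question of Dujardin \cite{Duj} on endomorphisms of $\P^2$. Corollary~\ref{cor:real} resembles the dichotomy of Bonatti, D\'iaz and Pujals \cite{BDP}, in which non-real eigenvalues at every index are perturbed to a homothety. There, each matrix of a long product can be perturbed separately. Here a perturbation acts on all occurrences of a generator at once.

\section{Accidental relations imply density}\label{sec:easy}

\begin{lemma}\label{lem:zass}
The set $\Den$ is open and its closure contains $\Rel$.
\end{lemma}

\begin{proof}
By the theorem of Zassenhaus \cite[Ch.~VIII]{Rag}, there is an open neighborhood $\Omega$ of $0$ in $\lieg$ such that, for any discrete subgroup, the vectors $X\in\Omega$ with $\exp X$ in the subgroup generate a nilpotent Lie algebra. So if $\rho_\lambda(\Gamma)$ contains the exponentials of vectors of $\Omega$ which span $\lieg$ over $\K$, it is not discrete, hence it is dense. This condition is open and holds on $\Den$.

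Let $\gamma\in\ker\rho_{\lambda_0}\setminus\Gamma_0$, and put $X(\lambda)=\log\rho_\lambda(\gamma)$ near $\lambda_0$. This map is not identically zero. Choose finitely many $h_i\in\Gamma$ such that the $\Ad\rho_{\lambda_0}(h_i)$ span $\End_\K\lieg$. If $\lambda$ is close to $\lambda_0$ and $X(\lambda)\neq0$, the vectors $\Ad\rho_\lambda(h_i)X(\lambda)$ lie in $\Omega$ and span $\lieg$. Hence $\lambda\in\Den$.
\end{proof}

\section{Bifurcations are robust}\label{sec:robust}

In this section $\K=\C$ and $\alpha\in\Delta$ is fixed.

\subsection{A bifurcation produces an elliptic element}

When an element ceases to be $\alpha$-proximal, other gaps may close at the same time. We first show that this can be avoided by changing the element.

\begin{propo}\label{prop:elliptic}
Every neighborhood of a point $\lambda_0\in\Bif_\alpha$ contains a parameter with an active $\alpha$-elliptic element.
\end{propo}

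\begin{proof}
Choose $a\in\Gamma$ loxodromic at $\lambda_0$. On a small ball $U$ around $\lambda_0$ we may assume that $a_\lambda=\rho_\lambda(a)$ lies in $T$, with $|\beta(a_\lambda)|>1$ for all $\beta\in\Delta$. Put
\[
f_\gamma(\lambda)=v_\alpha^*(\rho_\lambda(\gamma)v_\alpha),\qquad Y_\beta=\{gB:v_\beta^*(gv_\beta)=0\}.
\]
The $Y_\beta$ are the opposite Schubert divisors of $\FF$. They are irreducible and distinct.

\emph{First step: some $f_\gamma$ vanishes in $U$ without being identically zero.}
Suppose not, and let $\gamma$ be $\alpha$-proximal at some $\lambda_1\in U$. By Zariski density we can choose $h_i,h_j'\in\Gamma$ such that, at $\lambda_1$, the vectors $\rho_\lambda(h'_j)v_\alpha$ form a basis of $V_\alpha$ and avoid the repelling hyperplane of $\gamma$, while the forms $v_\alpha^*\circ\rho_\lambda(h_i)$ form a basis of $V_\alpha^*$ and do not vanish on its attracting line.

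For large $n$ the functions $\frac1n\log|f_{h_i\gamma^nh_j'}|$ are then pluriharmonic on $U$, and locally uniformly bounded above. Near $\lambda_1$ they converge to the logarithm $L_1(\lambda)$ of the spectral radius of $\rho_\lambda(\gamma)$ on $V_\alpha$. By Harnack's theorem they converge on all of $U$ to a pluriharmonic function, which does not depend on $i,j$. By Gelfand's formula this function equals $L_1$ wherever our vectors and forms are bases, hence everywhere by continuity.

We conclude with the minimum principle, as in \cite{MB}. The logarithm $L_2$ of the spectral radius on $\wedge^2V_\alpha$ is plurisubharmonic. So $\ell_\alpha(\rho_\lambda(\gamma))=2L_1-L_2$ is plurisuperharmonic, non-negative, and positive at $\lambda_1$. It is therefore positive on $U$. Thus the family is $\alpha$-stable on $U$, a contradiction.

\emph{Second step: separating the divisors.}
Restrict the family to a disc, with coordinate $\lambda$, on which $f_\gamma$ has an isolated zero at $0$. For each $\beta$, decompose into weight vectors:
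\[
\rho_\lambda(\gamma)v_\beta=\sum_\nu\lambda^{k_\nu}e_\nu(\lambda),\qquad e_\nu(0)\ne0,
\]
omitting the components which vanish identically. Consider the affine functions $c\mapsto\log|\nu(a_0)|-ck_\nu$. For $\beta=\alpha$ and small $c>0$, the largest one is that of $\omega_\alpha$, whose slope is negative. For large $c$, the largest one has slope zero. So we can fix $c>0$ at which, for $\beta=\alpha$, the maximum is attained by two weights with different exponents $k_\nu$.

Substitute $\lambda=e^{-cn}y$ with $y\in\C^*$. Then $\nu(a_\lambda)^n/\nu(a_0)^n\to1$. Along a subsequence, for every $\beta$ and locally uniformly in $y$,
\[
[\rho_\lambda(a^n\gamma)v_\beta]\longrightarrow\Big[\sum\epsilon_\nu\, y^{k_\nu}e_\nu(0)\Big],
\]
where $|\epsilon_\nu|=1$ and the sum is over the weights which attain the maximum at $c$. So the flags $\rho_\lambda(a^n\gamma)B$ converge to an algebraic map $C:\C^*\to\FF$ whose projection to $\P V_\alpha$ is not constant. Extend $C$ to $\P^1$.

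Every translate of this curve meets the hyperplane section $Y_\alpha$. By Kleiman's theorem, there is $h\in\Gamma$ such that the curve $\rho_0(h)C$ avoids the sets $Y_\alpha\cap Y_\beta$, $\beta\ne\alpha$, which have codimension two, and such that $\rho_0(h)C(0)$ and $\rho_0(h)C(\infty)$ are not in $Y_\alpha$. Put $\gamma'=ha^n\gamma$ with $n$ large. By Hurwitz's theorem, there is a closed disc $D\subset U$ on which $\rho_\lambda(\gamma')B$ avoids all the $Y_\beta$ with $\beta\ne\alpha$, and such that $f_{\gamma'}$ vanishes in $D$ but not on $\partial D$.

\emph{Third step.}
Let $g_n(\lambda)=\rho_\lambda(\gamma'a^n)$. On $V_\beta$, the endomorphisms $\omega_\beta(a_\lambda)^{-n}g_n(\lambda)$ converge uniformly on $D$ to $\rho_\lambda(\gamma')P_\beta$, which has rank one and trace $v_\beta^*(\rho_\lambda(\gamma')v_\beta)$. For large $n$, it follows that $g_n(D)\subset G_\alpha$ and that $g_n$ is $\alpha$-proximal on $\partial D$. If $g_n$ were $\alpha$-proximal on all of $D$ for infinitely many $n$, its normalized top eigenvalues would be zero-free holomorphic functions converging uniformly to $f_{\gamma'}$. This contradicts Hurwitz's theorem.

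So, for large $n$, the holomorphic function $\tau_\alpha\circ g_n$ takes values both in $[0,4]$ and outside $[0,4]$ on the interior of $D$. It is then an open map, and it takes a value in $(0,4)$.
\end{proof}

\subsection{A criterion for robust bifurcations}

\begin{definition}
The set $\Rob_\alpha$ is the union of the open sets $U$ with the following property: for every holomorphic disc in $U$ on which some $t_\gamma$ is not constant, the family restricted to this disc has an active $\alpha$-elliptic element at some parameter.
\end{definition}

An active $\alpha$-elliptic element is $\alpha$-proximal at some nearby parameters. So $\Rob_\alpha\subset\Bif_\alpha$ as soon as the family has at least one modulus.

Let $H=\PGL(E)$. We give $H$ a right-invariant Riemannian distance, and denote by $H_1$ the closed unit ball around the identity. A subset of $H$ is a \emph{$\delta$-net} if it comes within $\delta$ of every point of $H_1$.

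\begin{lemma}\label{lem:net}
If $\delta$ is small enough, every $\delta$-net generates a dense subsemigroup of $H$.
\end{lemma}

\begin{proof}
Let $\delta<1/2$, and let $\Sigma$ be the closed semigroup generated by a $\delta$-net. If $d(g,1)\ge1$, there is $\sigma\in\Sigma$ with $d(\sigma g,1)=d(\sigma,g^{-1})\le d(g,1)-1+\delta$. So any element can be brought into $H_1$ by left multiplication by $\Sigma\cup\{1\}$.

Given $s\in\Sigma$, choose inductively $\sigma_n\in\Sigma\cup\{1\}$ such that $g_n=\sigma_ns\cdots\sigma_1s$ lies in $H_1$. By compactness, there are $n\ge m+2$ for which $g_ng_m^{-1}=\sigma_ns\cdots\sigma_{m+1}s$ is arbitrarily close to $1$. Hence $s^{-1}\in\Sigma$, and $\Sigma$ is a group. Finally, some finite subset of $H_1$ generates a dense subgroup, and this property is open by the argument of Lemma~\ref{lem:zass}. So $\Sigma=H$ for small $\delta$.
\end{proof}

\begin{propo}\label{prop:criterion}
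Let $\lambda_k\to\lambda_\infty$ in $\Lambda$. Suppose that for every $M\in H$ there are $\gamma_k(M)\in\Gamma$ such that $\rho_{\lambda_k}(\gamma_k(M))$ tends to $M$. Then $\lambda_k\in\Rob_\alpha$ for large $k$.
\end{propo}

\begin{proof}
\emph{Choice of a semigroup.}
Let $\varepsilon=\delta/5$, with $\delta<1/2$ as in Lemma~\ref{lem:net}, and take a finite $\varepsilon$-net $\mathcal M$ containing $1$. By Zariski density, every element of $\Gamma$ is a product of two elements which are admissible at $\lambda_\infty$. So $\Gamma$ has a finite set of admissible generators $h_j$. Let $S$ consist of the elements $\gamma_k(M)$, $M\in\mathcal M$, and of the elements $\gamma_k(1)h_j\gamma_k(1)$. It generates $\Gamma$ as a group. We write $S^+$ for the semigroup it generates.

For $k$ large and $\lambda$ in a small neighborhood $U$ of $\lambda_k$, each $\rho_\lambda(s)$, $s\in S$, is as close as we wish, in the sense of Section~\ref{sub:elements}, to an element $M_s$ of a fixed finite subset of $H$. The $M_s$ include all of $\mathcal M$. We apply Lemma~\ref{lem:pingpong} to the projectors $P_\beta$, $\beta\ne\alpha$, and $\wedge^2\Pi$. It follows that $\rho_\lambda(S^+)\subset G_\alpha$, and that the action of $\rho_\lambda(S^+)$ on $\wedge^2V_\alpha$ stays in an arbitrarily small closed neighborhood $\mathcal V$ of $[\wedge^2\Pi]$.

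From now on all endomorphisms act on $V_\alpha$. The planes $\rho_\lambda(\gamma)E$, $\gamma\in S^+\cup\{1\}$, and their limits are close to $E$, and we identify them with $E$ by means of $\Pi$. We can thus arrange the following, for all $\lambda\in U$.
\begin{enumerate}
\item[(a)] The elements of $\mathcal V$ have non-zero trace and do not vanish on $\wedge^2E$.
\item[(b)] The map induced by $\rho_\lambda(s)$ from any of these planes to its image is within $\varepsilon$ of $M_s$.
\item[(c)] If $p$ has rank two and $[\wedge^2p]\in\mathcal V$, the projection along $\ker p$ from any of these planes to $E$ is within $\varepsilon$ of the identity.
\end{enumerate}

Let $D\subset U$ be a disc on which there is no active $\alpha$-elliptic element. We must show that the $t_\gamma$ are constant on $D$. Fix two points of $D$, and call $\rho$ and $\rho'$ the corresponding representations. For $\gamma\in S^+$, the holomorphic function $\tau_\alpha(\rho_\lambda(\gamma))$ on $D$ is constant or omits $[0,4]$. So $\ell_\alpha(\rho_\lambda(\gamma))$ is constant, or positive and harmonic. Harnack's inequality gives a constant $C$ such that
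\begin{equation}\label{eq:harnack}
C^{-1}\ell_\alpha(\rho(\gamma))\le\ell_\alpha(\rho'(\gamma))\le C\,\ell_\alpha(\rho(\gamma))\qquad(\gamma\in S^+).
\end{equation}

\emph{Limits of rank two.}
By (b) we can choose $s_1,s_2,\dots\in S$ so that, with $b_n=s_n\cdots s_1$, the map $\rho(b_n):E\to\rho(b_n)E$ stays within $2\varepsilon$ of the identity. It suffices to take $M_{s_{n+1}}$ within $\varepsilon$ of the inverse of this map. Pass to a subsequence such that $[\rho(b_n)]\to[p]$ and $[\rho'(b_n)]\to[p']$.

Let $\sigma_1\ge\sigma_2$ be the first two singular values of $\rho(b_n)$, and $\sigma_1^E\ge\sigma_2^E$ those of its restriction to $E$. By (a), then by the choice of $b_n$,
\[
\sigma_1\sigma_2\le C_1\sigma_1^E\sigma_2^E\le C_2(\sigma_2^E)^2\le C_2\sigma_2^2 .
\]
Hence $\wedge^2p\ne0$. By Lemma~\ref{lem:pingpong}, $\wedge^2p$ has rank one, so $p$ has rank two. The same lemma shows that $p'$ has rank at most two.

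By (a), for every $\gamma\in S^+$ the endomorphism $p\rho(\gamma)$ has two non-zero eigenvalues, so $\ell_\alpha(\rho(b_n\gamma))$ is bounded in $n$. Since $\rho'(S^+)$ is Zariski dense, it spans $\End V_\alpha$, and we can choose $\gamma$ with $\tr(p'\rho'(\gamma))\ne0$. If $p'$ had rank one, $\ell_\alpha(\rho'(b_n\gamma))$ would go to infinity, contradicting \eqref{eq:harnack}. So $p'$ has rank two as well.

\emph{A limit semigroup.}
Let $F$ and $F'$ be the images of $p$ and $p'$. For $\gamma\in S^+$, the maps $p\rho(\gamma)$ and $p'\rho'(\gamma)$ induce elements $A_\gamma\in\PGL(F)$ and $A'_\gamma\in\PGL(F')$. Let $\Sigma$ be the closure of the set of pairs $(A_\gamma,A'_\gamma)$. It is a semigroup, because $A_{\gamma b_n\eta}\to A_\gamma A_\eta$, and likewise for $A'$. Applying \eqref{eq:harnack} to $b_n\gamma$ gives
\begin{equation}\label{eq:harnack2}
C^{-1}\ell(A)\le\ell(A')\le C\,\ell(A)\qquad\text{for }(A,A')\in\Sigma.
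\end{equation}
The map $p:E\to F$ is within $2\varepsilon$ of the identity. By (b) and (c), $A_s$ is within $4\varepsilon$ of $M_s$ for $s\in S$. By Lemma~\ref{lem:net}, the first projection of $\Sigma$ is dense.

Both projections are proper on $\Sigma$. Indeed, let $(A_n,A_n')\in\Sigma$ with $A_n$ bounded. By \eqref{eq:harnack2}, $\ell(A_n'A'_\gamma)$ is bounded for each $\gamma$. Taking lifts to $\SL(F')$, the traces of $A_n'A_\gamma'$ are bounded. The lifts of the $A'_\gamma$ span $\End F'$, so $A_n'$ is bounded. The other case is symmetric.

Consequently the first projection is onto. Its fiber over $1$ is a compact subsemigroup of a group, hence a group. It follows that $\Sigma$ is a closed subgroup. The kernel of the second projection is a compact normal subgroup of $\PGL(F)$, so it is trivial. By dimension the second projection is onto, and then the kernel of the first is trivial for the same reason. Thus $\Sigma$ is the graph of a continuous isomorphism $\PGL(F)\to\PGL(F')$.

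Such an isomorphism is induced by a linear or antilinear map, so it preserves $\re\tau$. For all $\gamma\in S^+$ we obtain
\[
\re\frac{(\tr p\rho(\gamma))^2}{\tr\wedge^2(p\rho(\gamma))}=\re\frac{(\tr p'\rho'(\gamma))^2}{\tr\wedge^2(p'\rho'(\gamma))}.
\]
The left side is not constant, since the $A_\gamma$ are dense. So this is a non-trivial real algebraic relation between $\rho(\gamma)$ and $\rho'(\gamma)$. By Lemma~\ref{lem:goursat}, each $\re t_\gamma$ takes the same value at our two points. These were arbitrary, so the $t_\gamma$ are constant on $D$.
\end{proof}

\subsection{An elliptic element produces robust bifurcations}

\begin{propo}\label{prop:robust}
The open set $\Rob_\alpha$ contains $\Den$, and its closure contains $\Bif_\alpha$.
\end{propo}

\begin{proof}
Let $M\in H$, let $\tilde M$ be a lift to the copy of $\SL(2,\C)$ attached to $\alpha$, and let $z$ be as in \eqref{eq:normal}. Then $\tilde Mz^k$ tends to $M$. So Proposition~\ref{prop:criterion} applies to the constant sequence at any point of $\Den$.

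By Proposition~\ref{prop:elliptic}, it remains to approximate by points of $\Rob_\alpha$ a parameter $\lambda_\infty$ with an active $\alpha$-elliptic element $\gamma$. Near $\lambda_\infty$ we may assume that $\rho_\lambda(\gamma)\in T$, with $|\beta(\rho_\lambda(\gamma))|>1$ for $\beta\ne\alpha$. Write $d(y)=\diag(y,1)\in H$. The element $\rho_\lambda(\gamma)$ acts on $\P E$ as $d(m(\lambda))$, where $m(\lambda)=\alpha(\rho_\lambda(\gamma))$ is not constant and $|m(\lambda_\infty)|=1$. Moving $\lambda_\infty$ slightly, we may assume that $m(\lambda_\infty)$ is not a root of unity.

By real Zariski density there is $h\in\Gamma$, admissible at $\lambda_\infty$, such that
\[
M=\pi(\rho_{\lambda_\infty}(h))=\begin{pmatrix}p&q\\ r&s\end{pmatrix},\qquad pqrs\ne0,\quad |p|\ne|s| .
\]
We assume $|s|>|p|$; in the other case one reverses the inequalities below. Choose $\lambda_k\to\lambda_\infty$ with $|m(\lambda_k)|>1$. Let $\mathcal S\subset H$ be the set of elements to which some sequence $\rho_{\lambda_k}(\gamma_k)$ tends. It is a semigroup, and by Proposition~\ref{prop:criterion} it is enough to prove that $\mathcal S=H$.

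For $|y|\ge1$ there are integers $n_k\to\infty$ with $m(\lambda_k)^{n_k}\to y$. One first adjusts the modulus, then corrects the argument by adding integers which grow slowly enough, using that the powers of $m(\lambda_\infty)$ are dense in the circle. So $d(y)\in\mathcal S$. Taking $y=1$ and the words $\gamma^{n_k}h\gamma^{n_k}$, we get $M\in\mathcal S$.

The function $\tau(d(y)M)=(py+s)^2/(y\det M)$ is not constant and vanishes at $-s/p$. So there is $y_0$ close to $-s/p$, with $|y_0|>1$ and $py_0\ne s$, such that $J=d(y_0)M$ has finite order $n\ge3$. The map
\[
(y_1,\dots,y_n)\longmapsto d(y_1)M\cdots d(y_n)M
\]
sends $(y_0,\dots,y_0)$ to the identity, and sends nearby points into $\mathcal S$. The image of its differential is spanned by the vectors $\Ad(J^i)X$, where $X=\diag(1,-1)$.

The operator $\Ad J$ has three distinct eigenvalues, and $X$ has a non-zero component on each eigenline. For the eigenvalue $1$, this is because $\tr(JX)\neq0$. For the other two, it is because $J$ and $X$ have no common eigenvector, as $qr\ne0$. So the differential is onto, and $\mathcal S$ contains a neighborhood of the identity. Since $H$ is connected, $\mathcal S=H$.
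\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:robust}]
We have $\Rob_\alpha\subset\Bif_\alpha\subset\overline{\Rob_\alpha}$, which gives the first assertion. The closed set $\Bif_\alpha$ contains $\Den$, hence also $\Rel$ by Lemma~\ref{lem:zass}. This gives the second.
\end{proof}

\section{Bifurcation of all the roots implies accidental relations}\label{sec:sweep}

Now $\K$ is $\R$ or $\C$. Fix a reduced expression $w_0=s_{\alpha_N}\cdots s_{\alpha_1}$, and put $w^{(j)}=s_{\alpha_j}\cdots s_{\alpha_1}$. The goal of the first three subsections is the following.

\begin{propo}\label{prop:relation}
Suppose that $\rho_{\lambda_*}(\gamma_j)$ is $\alpha_j$-elliptic for $j=1,\dots,N$, and that the $N$ functions $\tau_{\alpha_j}(\rho_\lambda(\gamma_j))$ have independent differentials at $\lambda_*$. Then $\lambda_*$ lies in the closure of $\Rel$.
\end{propo}

\subsection{Schubert cells}\label{sub:schubert}

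For $w\in W$, let $X_w=BwB/B$ and $X^w=B^-wB/B$ be the Schubert cell and the opposite cell. Their closures have complementary dimensions and intersection number one.

Let $\alpha$ be a simple root such that $s_\alpha w$ is longer than $w$. Consider the roots $\nu$ for which $w^{-1}\nu$ is negative. They include $-\alpha$ and do not include $\alpha$. Writing $x_\nu$ for the parametrizations of the root subgroups, we get a chart of $\FF$ centered at $wB$:
\[
(u,c,v)\longmapsto\prod_{\nu>0}x_\nu(u_\nu)\cdot x_{-\alpha}(c)\cdot\prod_{\nu<0,\ \nu\ne-\alpha}x_\nu(v_\nu)\cdot wB .
\]
In this chart $X^w=\{u=0\}$. An element $z$ as in \eqref{eq:normal} acts by
\begin{equation}\label{eq:action}
z\cdot(u,c,v)=\big((\nu(z)u_\nu),\,c,\,(\nu(z)v_\nu)\big).
\end{equation}
It expands every $u_\nu$ and contracts every $v_\nu$.

Let $Q\supset B$ be the minimal parabolic subgroup attached to $\alpha$. The orbit $QwB/B=X_w\cup X_{s_\alpha w}$ is a dense open subset of $\overline{X_{s_\alpha w}}$. It fibers equivariantly over $Q/B=\P^1$, with fiber $X_w$. The group $x_{-\alpha}(\K)$ normalizes the subgroup parametrized by $u$, so the fiber over the point $c\in\K$ is $\{(u,c,0)\}$. The only fixed points of the rotation group on $\P^1(\C)$ are $c=\pm i$. Consequently, for $c_0^2\ne-1$, the map
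\begin{equation}\label{eq:param}
(u,\theta)\longmapsto r_\theta\cdot(u,c_0,0)
\end{equation}
is an immersion. Its image is the set of $\K$-points of $QwB/B$ outside the fibers over $\pm i$.

\subsection{Sweeping out the flag variety}

Under the hypotheses of Proposition~\ref{prop:relation}, we replace $\Lambda$ by a small submanifold of dimension $N$ through $\lambda_*$. We may assume that the decompositions \eqref{eq:normal} of the $\rho_\lambda(\gamma_j)$ are defined on $\Lambda$, and that their angles $\zeta_1,\dots,\zeta_N$ are coordinates. Put
\[
\Lambda_j=\{\lambda:\zeta_i(\lambda)=\zeta_i(\lambda_*)\text{ for all }i>j\}.
\]
We may also assume that some $a\in\Gamma$ is loxodromic on $\Lambda$, with $\rho_\lambda(a)\in T$ and with attracting flag $B$. For $g\in\Gamma$, define $\xi_g:\Lambda\to\FF$ by $\xi_g(\lambda)=\rho_\lambda(g)B$.

We say that $\lambda\in\Lambda_j$ is \emph{$j$-sweeping} if there are $g_n\in\Gamma$, and analytic maps $\varphi_n$ from balls exhausting $\K^j$ to $\Lambda_j$, such that:
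\begin{itemize}
\item $\varphi_n$ converges to the constant map $\lambda$;
\item $\xi_{g_n}\circ\varphi_n$ converges to an immersion $\Psi:\K^j\to\FF$, whose image is the set of $\K$-points of a smooth dense Zariski open subset of a $G$-translate of $\overline{X_{w^{(j)}}}$.
\end{itemize}
Convergence is in the $C^1$ sense on compact sets. The proof of the next lemma is a version with parameters of the inclination lemma of hyperbolic dynamics.

\begin{lemma}\label{lem:sweep}
For $0\le j\le N$, there are $j$-sweeping points arbitrarily close to $\lambda_*$.
\end{lemma}

\begin{proof}
The point $\lambda_*$ is $0$-sweeping. Let $\lambda_1$ be $j$-sweeping, with $j<N$. We find a $(j+1)$-sweeping point arbitrarily close to $\lambda_1$. Put $w=w^{(j)}$, $\alpha=\alpha_{j+1}$, $\gamma=\gamma_{j+1}$, and write
\[
\rho_\lambda(\gamma)=\kappa(\lambda)\,r_{\zeta(\lambda)}\,z(\lambda)\,\kappa(\lambda)^{-1}.
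\]
Inside $\Lambda_{j+1}$, the submanifold $\Lambda_j$ is defined by $\zeta=\zeta_*$, where $\zeta_*$ is real.

Let $Y=\{u=0,\ c^2\ne-1\}$, a dense open subset of $X^w$. By Kleiman's theorem, a generic translate of a dense open subset of $\overline{X_w}$ meets $Y$ transversally in exactly one complex point. When $\K=\R$ this point is real, by uniqueness. So there is $h\in\Gamma$ such that the map $\kappa(\lambda_1)^{-1}\rho_{\lambda_1}(h)\Psi$ meets $Y$ transversally. This map is the $C^1$ limit of $(\kappa^{-1}\xi_{hg_n})\circ\varphi_n$, and transverse intersections persist.

Fix a large $n$ and put $g=hg_n$. We obtain $\lambda_2\in\Lambda_j$, close to $\lambda_1$, near which we can write $\kappa^{-1}\xi_g=(u,c,v)$ with
\[
u(\lambda_2)=0,\qquad c(\lambda_2)^2\ne-1,\qquad du|_{T_{\lambda_2}\Lambda_j}\text{ invertible}.
\]
Thus $(u,\zeta)$ is a system of coordinates on $\Lambda_{j+1}$ near $\lambda_2$.

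For $(\tilde u,\theta)\in\K^j\times\K$, let $\psi_k(\tilde u,\theta)$ be the point with coordinates
\[
\zeta=\zeta_*+\theta/k,\qquad u_\nu=\nu(z(0,\zeta))^{-k}\,\tilde u_\nu .
\]
The maps $\psi_k$ are defined on balls exhausting $\K^{j+1}$, and they converge to $\lambda_2$. Since $u$ is exponentially small in $k$, we have $\nu(z(u,\zeta))^k/\nu(z(0,\zeta))^k\to1$. Let $k\to\infty$ along a sequence for which $r_{k\zeta_*}\to1$. By \eqref{eq:action},
\[
\xi_{\gamma^kg}\circ\psi_k=\kappa\, r_{k\zeta_*}r_\theta\, z^k\cdot(u,c,v)\longrightarrow\kappa(\lambda_2)\,r_\theta\cdot(\tilde u,c(\lambda_2),0).
\]
The convergence is locally uniform. When $\K=\R$ the formulas and the estimates remain valid for complex $(\tilde u,\theta)$, so in both cases it is $C^1$. The limit is a translate of the map \eqref{eq:param}. Hence $\lambda_2$ is $(j+1)$-sweeping.
\end{proof}

\subsection{Creating a relation}

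\begin{proof}[Proof of Proposition~\ref{prop:relation}]
Let $\lambda_1$ be an $N$-sweeping point close to $\lambda_*$. The map $\Psi$ is now a local diffeomorphism onto a Zariski open subset of $\FF$. Choose $h\in\Gamma$ such that $\rho_{\lambda_1}(h)^{-1}B$ is in its image. For $g=hg_n$ with $n$ large, there is $\lambda_2$ close to $\lambda_1$ such that
\[
\xi_g(\lambda_2)=B,\qquad \xi_g\text{ is a submersion at }\lambda_2 .
\]
Suppose that $\lambda_2\notin\Rel$, so that $\ker\rho_{\lambda_2}\subset\ker\rho_\lambda$ for all $\lambda$. The group $\rho_{\lambda_2}(\langle a,g\rangle)$ lies in $B$, so it is solvable. Then $\rho_\lambda(\langle a,g\rangle)$ is solvable for every $\lambda$, and a subgroup of finite index fixes a complex flag $x$. Both $x$ and $\rho_\lambda(g)^{-1}x$ are fixed by a power of $\rho_\lambda(a)$. Hence each $\lambda$ satisfies one of the finitely many equations
\[
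\rho_\lambda(g)\,w'B=wB,\qquad w,w'\in W .
\]
These equations are analytic, so one of them holds identically near $\lambda_2$.

The relative position of $\xi_g(\lambda)$ and $wB$ is then constant, equal to that of $B$ and $w'B$. As $\xi_g$ is a submersion, this is the open relative position. So $w'=w_0$, and evaluating at $\lambda_2$ gives $w=w_0$. Thus $\rho_{\lambda_2}(g)$ fixes $B$ and $w_0B$. It lies in $T$ and commutes with $\rho_{\lambda_2}(a)$. By our assumption, $\rho_\lambda(g)$ commutes with $\rho_\lambda(a)$ for all $\lambda$, so it fixes the attracting flag $B$. Then $\xi_g$ is constant, which is absurd.
\end{proof}

\subsection{End of the proof in the complex case}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $\Rob=\bigcap_\alpha\Rob_\alpha$. By Proposition~\ref{prop:robust}, this open set is dense in the interior of $\bigcap_\alpha\Bif_\alpha$ and contains $\Den$. In view of Lemma~\ref{lem:zass}, the equality of the three closures follows once we prove that $\Rob\subset\overline{\Rel}$.

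Let $U$ be a small open set which has the property defining $\Rob_\alpha$ for every $\alpha$. Choose a submanifold of $U$ of dimension $N$ on which $N$ of the functions $t_\gamma$ are coordinates. We work in this submanifold.

Suppose that $j<N$ and that we have found a parameter at which $\gamma_i$ is $\alpha_i$-elliptic for $i\le j$, the functions $\tau_i=\tau_{\alpha_i}(\rho_\lambda(\gamma_i))$ having independent differentials. Their common level set contains a small embedded disc $D$ on which these properties persist. Some $t_\gamma$ is not constant on $D$. So there is an active $\alpha_{j+1}$-elliptic element $\gamma_{j+1}$ for the family restricted to $D$. The corresponding function $\tau_{j+1}$ is open on $D$ and has isolated critical points. We can therefore choose a point of $D$ where $\tau_{j+1}\in(0,4)$ and $d\tau_{j+1}|_D\ne0$. At this point $d\tau_1,\dots,d\tau_{j+1}$ are independent. After $N$ steps, Proposition~\ref{prop:relation} shows that $U$ meets $\Rel$.

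Finally, conditions (1), (2) and (3) say that an open set is disjoint from $\Rel$, from $\Den$, and from the interior of $\bigcap_\alpha\Bif_\alpha$ respectively. For (1) this uses analytic continuation. They are therefore equivalent.
\end{proof}

\subsection{End of the proof in the real case}

We use an elementary remark. Let $A$ be a real $2\times2$ matrix with positive determinant and singular values $\sigma_1,\sigma_2$. Then, for some $\theta_0$,
\begin{equation}\label{eq:rot}
\tau(r_\theta A)=\frac{(\sigma_1+\sigma_2)^2}{\sigma_1\sigma_2}\cos^2(\theta-\theta_0).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{th:real}]
Let $\gamma_\alpha$ be the given elliptic elements. By Baire's theorem there is $\lambda_*$, arbitrarily close to $\lambda_0$, with two properties. First, each $\rho_{\lambda_*}(\gamma_\alpha)$ is $\alpha$-elliptic, with an angle which is not a rational multiple of $\pi$. Second, every finite collection of functions $t_\gamma$ or $\tau_\alpha(\rho_\lambda(\gamma))$ defined at $\lambda_*$ has constant rank near $\lambda_*$. In particular the $dt_\gamma(\lambda_*)$ span a space of dimension at least $N$.

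Fix $\alpha$. Let $L_\alpha$ be the span of the differentials at $\lambda_*$ of the functions $\tau_\alpha(\rho_\lambda(\gamma))$, where $\gamma$ runs over the elements which are $\alpha$-elliptic at $\lambda_*$. We claim that $\dim L_\alpha\ge N$. Granting this for all $\alpha$, we can choose $\gamma_1,\dots,\gamma_N$ one after the other as in Proposition~\ref{prop:relation}. The theorem then follows from that proposition and Lemma~\ref{lem:zass}.

Choose finitely many of these functions whose differentials form a basis of $L_\alpha$. Let $\Lambda'$ be a small connected piece of their common level set through $\lambda_*$. By the constant rank property, for every $\gamma$ which is $\alpha$-elliptic at $\lambda_*$, the function $\tau_\alpha(\rho_\lambda(\gamma))$ is constant on $\Lambda'$ near $\lambda_*$. After a conjugation, $\rho_\lambda(\gamma_\alpha)=r_\zeta z(\lambda)$ on $\Lambda'$, with $\zeta$ constant and $\zeta/\pi$ irrational.

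Let $h\in\Gamma$ be admissible at $\lambda_*$, and put $M_\lambda=\pi(\rho_\lambda(h))$. Given $\theta$, choose $n_k,n_k'\to\infty$ with $r_{n_k\zeta}\to r_\theta$ and $r_{n'_k\zeta}\to1$. Then $\rho_\lambda(\gamma_\alpha^{n_k}h\gamma_\alpha^{n'_k}h)$ tends to $r_\theta M_\lambda^2$, uniformly on a connected neighborhood of $\lambda_*$ in $\Lambda'$ which does not depend on $\theta$. By \eqref{eq:rot}, for $\theta$ in some interval these elements are $\alpha$-elliptic at $\lambda_*$ when $k$ is large. Their functions $\tau_\alpha$ are then constant on this neighborhood, and so is the limit $\tau(r_\theta M_\lambda^2)$.

By analytic continuation in $\theta$, and then in $\lambda$,
\[
\tau\big(\pi(\rho_\lambda(h))^2\big)=\tau\big(\pi(\rho_{\lambda_*}(h))^2\big)
\]
for all $\lambda\in\Lambda'$ and $h\in\Gamma$ such that both sides are defined. By Lemma~\ref{lem:goursat}, all the $t_\gamma$ are constant on $\Lambda'$. So their differentials at $\lambda_*$ lie in $L_\alpha$, and the claim follows.
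\end{proof}

\section{Representation varieties}

Zariski density is an open condition in $\Hom(\Gamma,G)$. Indeed it means that the image contains a loxodromic element and acts irreducibly on the real vector space $\lieg$. When $\Gamma$ is a non-abelian free group, it is well known to be a dense condition too.

\subsection{Complex groups}

\begin{proof}[Proof of Corollary~\ref{cor:def}]
The smooth points of the reduced variety $\Hom(\Gamma,G)$ form a dense open set. Let $\Lambda$ be a connected component of the set of Zariski dense smooth points. By the hypothesis on the presentation, $\dim\Lambda\ge2\dim G$. By Lemma~\ref{lem:goursat}, a common level set of all the $t_\gamma$ is contained in finitely many conjugacy classes. So the family has at least $\dim G\geq N$ moduli. By Theorem~\ref{th:main}, the open set $\Den\cup\bigcup_\alpha\Stab_\alpha$ is dense in $\Lambda$, and (1) holds on $\Den$. By Theorem~\ref{th:robust}, (2) holds on each $\Stab_\alpha$.

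Let $\Gamma$ be free. An open set of faithful representations, or of discrete ones, contains no point of type (1). So it contains an open set $U$ on which the family is $\alpha$-stable for some $\alpha$. By Borel's theorem, for $\gamma\ne1$ the set $\{\rho(\gamma):\rho\in U\}$ has non-empty interior, so it contains a loxodromic element. Hence $\rho(\gamma)$ is $\alpha$-proximal for all $\rho\in U$.
\end{proof}

\subsection{Free subgroups of $\SL(d,\R)$}

\begin{proof}[Proof of Corollary~\ref{cor:real}]
As above, each component of the set of Zariski dense representations has at least $N$ moduli. By Borel's theorem, every $\alpha$-elliptic element is active. Let $\mathcal E$ be the open set of Zariski dense representations whose image contains an $\alpha$-elliptic element for every $\alpha$. It contains the open set $\mathcal D$ of dense representations. By Theorem~\ref{th:real}, both $\mathcal D$ and the set of non-faithful representations are dense in $\mathcal E$.

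Let $\mathcal R$ be the set of Zariski dense $\rho$ such that, for each $\gamma\ne1$, the eigenvalues of $\rho(\gamma)$ satisfy no non-trivial relation $\prod\mu_i^{n_i}=1$ with $\sum n_i=0$. It is residual by Borel's theorem. We claim that if $\rho\in\mathcal R$ and some $\rho(\gamma)$, $\gamma\ne1$, is not $\alpha$-proximal, then $\rho(\Gamma)$ contains an $\alpha$-elliptic element.

Let $I$ be the set of simple roots $\beta$ for which $\rho(\gamma)$ is not $\beta$-proximal. The eigenvalues of $\rho(\gamma)$ are distinct, and two of them have the same modulus only if they are complex conjugate. So we may assume that $\rho(\gamma)$ is block diagonal, with blocks of strictly decreasing moduli. There is one $2\times2$ similarity block for each $\beta\in I$, and the other blocks have size one. The angles of the similarities and $\pi$ are rationally independent.

For $\beta\in I$, write $\Pi_\beta$ and $\pi_\beta$ for the objects of Section~\ref{sub:elements} attached to $\beta$. Choose $h\in\Gamma$ such that, for each $\beta\in I$, $\rho(h)$ is admissible and $\pi_\beta(\rho(h))^2$ is not a rotation. Given any angles $(\theta_\beta)_{\beta\in I}$, suitable elements $\rho(\gamma^nh\gamma^{n'}h)$ converge in $\P\End V_\beta$ to $r_{\theta_\beta}\pi_\beta(\rho(h))^2\Pi_\beta$ for $\beta\in I$, and to $P_\beta$ for $\beta\notin I$. By \eqref{eq:rot} we can choose the angles so that $\tau(r_{\theta_\beta}\pi_\beta(\rho(h))^2)$ lies in $(0,4)$ for $\beta=\alpha$, and exceeds $4$ for the other $\beta\in I$. This proves the claim.

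The set $\mathcal E\setminus\mathcal D$ is nowhere dense, so $\mathcal R\setminus(\mathcal E\setminus\mathcal D)$ is residual. Let $\rho$ belong to it. If there is no index $j$ as in (1), the claim gives $\rho\in\mathcal E$, so $\rho$ is dense. If there is such an index, then $\rho\notin\mathcal E$, so $\rho$ is not dense, hence it is discrete. This proves (1).

For (2), suppose that $\rho(\gamma)$ has a non-real eigenvalue. The same holds for every $\rho'\in\mathcal R$ close to $\rho$. Then $\rho'(\gamma)$ fails to be proximal for one of the two simple roots, and its inverse fails for the other. By the claim, $\rho'\in\mathcal E$. So $\rho$ lies in the closure of $\mathcal E$.
\end{proof}

\begin{thebibliography}{Tso2}

\bibitem[BQ]{BQ} Y. Benoist and J.-F. Quint, \emph{Random walks on reductive groups}, Springer, 2016.

\bibitem[BPS]{BPS} J. Bochi, R. Potrie and A. Sambarino, \emph{Anosov representations and dominated splittings}, J. Eur. Math. Soc. 21 (2019).

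\bibitem[BD]{BD} C. Bonatti and L. J. D\'iaz, \emph{Persistent nonhyperbolic transitive diffeomorphisms}, Ann. of Math. 143 (1996).

\bibitem[BDP]{BDP} C. Bonatti, L. J. D\'iaz and E. R. Pujals, \emph{A $C^1$-generic dichotomy for diffeomorphisms: weak forms of hyperbolicity or infinitely many sinks or sources}, Ann. of Math. 158 (2003).

\bibitem[Bor]{Bor} A. Borel, \emph{On free subgroups of semi-simple groups}, Enseign. Math. 29 (1983).

\bibitem[CLP]{CLP} L. Carvajales, P. Lessa and R. Potrie, \emph{Quasi-isometric free group representations into $\SL_3(\R)$}, Ann. H. Lebesgue 8 (2025), 965--994.

\bibitem[DD]{DD} B. Deroin and R. Dujardin, \emph{Random walks, Kleinian groups, and bifurcation currents}, Invent. Math. 190 (2012).

\bibitem[DH]{DH} S. Dey and S. Hurtado, \emph{Remarks on discrete subgroups with full limit sets in higher rank Lie groups}, arXiv:2405.10209.

\bibitem[Duj]{Duj} R. Dujardin, \emph{Non-density of stability for holomorphic mappings on $\P^k$}, J. \'Ec. polytech. Math. 4 (2017), 813--843.

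\bibitem[GTV]{GTV} T. Gauthier, J. Taflin and G. Vigny, \emph{Sparsity of postcritically finite maps of $\P^k$ and beyond: a complex analytic approach}, arXiv:2305.02246.

\bibitem[Glu]{Glu} A. Glutsyuk, \emph{Instability of nondiscrete free subgroups in Lie groups}, Transform. Groups 16 (2011).

\bibitem[Kas]{Kas} F. Kassel, \emph{Geometric structures and representations of discrete groups}, Proceedings of the ICM, Rio de Janeiro, 2018.

\bibitem[Kle]{Kle} S. L. Kleiman, \emph{The transversality of a general translate}, Compositio Math. 28 (1974).

\bibitem[MB]{MB} F. Martin-Baillon, \emph{Lyapunov exponents and stability properties of higher rank representations}, arXiv:2011.00902.

\bibitem[Pot]{Pot} R. Potrie, \emph{Robust dynamics, invariant structures and topological classification}, Proceedings of the ICM, Rio de Janeiro, 2018.

\bibitem[Rag]{Rag} M. S. Raghunathan, \emph{Discrete subgroups of Lie groups}, Springer, 1972.

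\bibitem[Sul]{Sul} D. Sullivan, \emph{Quasiconformal homeomorphisms and dynamics II: structural stability implies hyperbolicity for Kleinian groups}, Acta Math. 155 (1985).

\bibitem[Tso1]{Tso1} K. Tsouvalas, \emph{Robust quasi-isometric embeddings inapproximable by Anosov representations}, arXiv:2402.09339.

\bibitem[Tso2]{Tso2} K. Tsouvalas, \emph{Robust quasi-isometric embeddings of virtually free groups}, arXiv:2603.25098.

\end{thebibliography}

\end{document}
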